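# The second Lyapunov exponent of the Hodge bundle tends to 1/2 in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zorich conjectured in 1997 that, as the genus grows, the second Lyapunov exponent of the Hodge bundle over the Teichmüller flow tends to 1 on hyperelliptic components of strata of Abelian differentials, and to 1/2 on all other components. The hyperelliptic case was proved by Yu and by Eskin, Kontsevich, Möller and Zorich. We prove the remaining case, and show that the first $g^{\theta}$ exponents other than $\lambda_1$ all tend to $1/2$, for an absolute constant $\theta>0$.

## 1. Introduction

Let $\mathcal C$ be a connected component of a stratum $\mathcal H(\kappa)$ in genus $g$, where $\kappa=(m_1,\dots,m_s)$ and all $m_i\ge1$. For the Masur–Veech measure, the Kontsevich–Zorich cocycle has positive exponents $1=\lambda_1>\lambda_2>\dots>\lambda_g>0$ [Fo, AV]. Ergodic sums of a typical mean-zero function over a typical interval exchange grow like $N^{\lambda_2}$ [Zo, Fo, Bu].

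Kontsevich and Zorich [KZ] conjectured that $\lambda_2\to1$ on hyperelliptic components and $\lambda_2\to1/2$ on all others. The following was known.

- The hyperelliptic case follows from the degree inequality of [EKMZ], together with [Yu] and [BEW].
- In genus two, $\lambda_2$ is $1/3$ or $1/2$ [Ba].
- The formula of [EKZ] for $\lambda_1+\dots+\lambda_g$ gives $\liminf\lambda_2\ge1/6$.
- An upper bound of $1/2$ holds for the twisted cocycle, and asymptotically on certain invariant loci of growing genus [RS].

I know of no earlier bound that keeps $\lambda_2$ away from $1$ on non-hyperelliptic components uniformly in $g$.

**Theorem.** *Let $\theta=10^{-6}$. For every $\epsilon>0$ there is $g_0$ such that, for every non-hyperelliptic component $\mathcal C$ of every stratum of genus $g\ge g_0$,*
$$|\lambda_k(\mathcal C)-\tfrac12|<\epsilon\qquad\text{for all } 2\le k\le g^{\theta}.$$

This completes the proof of the conjecture. The argument gives no rate of convergence, and $\theta$ is not optimized.

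**Outline.** Sections 2–4 show that an explicit random permutation model accounts for almost all of the Masur–Veech volume. They use Sabot's correspondence between flows and Markov chains [Sa], and conditioning on short cycles in the spirit of [RW]. Sections 5–6 show that, given the horizontal foliation, the remaining randomness makes vertical orbits behave like a rapidly mixing Markov chain. Section 7 deduces that the variance of a Bufetov cocycle doubles when time doubles. Section 8 concludes.

**Results used.**

**(A)** With labelled zeros and the normalization $\mathrm{Vol}=2\dim_{\mathbb C}\cdot\mathrm{Leb}\{\mathrm{area}\le1\}$, one has $\mathrm{Vol}\,\mathcal H(\kappa)=(4+o(1))/\prod(m_i+1)$, uniformly in $\kappa$ [Ag]. The two spin parities have asymptotically equal volumes [CMSZ], and hyperelliptic components are negligible [AEZ]. So for large $g$, each non-hyperelliptic component carries at least a third of the volume of its stratum.

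**(B)** An even permutation of $n$ points with $r<n$ fixed points is a product of two $n$-cycles in $2(n-1)!/(n-r+O(1))$ ways [Za].

**(C)** For almost every surface, each class $v$ in the unstable Oseledets space $E^u$ is represented by a unique Hölder additive cocycle $\Phi_v(x,t)$ over the vertical flow that is invariant under horizontal holonomy [Bu]. That is, the period of $v$ on a closed curve made of horizontal and vertical arcs is the sum of $\Phi_v$ over the vertical arcs.

We also use Cheeger's inequality, standard concentration inequalities, and the fact that a log-concave law of variance $R^2$ is unimodal, has density at most $1/R$, and has exponential tails at scale $R$.

**Conventions.** Fix a sequence of strata with $g\to\infty$. Put $d=2g+s$ and $\gamma=500\,\theta$. "Whp" means with probability tending to $1$. "With overwhelming probability" means with failure probability $O(d^{-C})$ for every $C$. We write $x\preceq y$ for $x\le d^{o(1)}y$, where the $o(1)$ is deterministic and uniform.

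## 2. Coordinates

Consider surfaces $X\in\mathcal H(\kappa)$ with unlabelled zeros and one marked regular point. Let $\mu$ be the probability measure proportional to $e^{-\mathrm{area}}\,d\mathrm{Leb}$. It is $SL_2(\mathbb R)$-invariant, the area is $(1+o(1))d$ whp, and given $X$ the marked point is uniform. By (A), the normalizing constant is
$$\mathcal Z=(2+o(1))\,d\,n_\kappa,\tag{2.1}$$
where $n_\kappa$ is the number of permutations of $d-2$ points with cycle lengths $m_i+1$.

We use zippered rectangles [Ve, Yo] over a horizontal segment $I$ that starts at the marked point. The data are:

- a pair $\pi=(\pi_t,\pi_b)$ of orders, *top* and *bottom*, on a set $\mathcal A$ of $d$ letters, taken up to relabelling;
- period coordinates $l_a+i\eta_a$, with $l_a>0$.

Proper partial sums of $\eta$ are positive in the top order and negative in the bottom order. The vertical first return map $T:I\to I$ exchanges intervals $I_a$ of lengths $l_a$. The return times $h_a$ are linear in $\eta$, and the area is $\sum l_ah_a$.

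Let $\alpha$ and $\beta$ be the last top and bottom letters. Put $*=\alpha$ if $\sum\eta_a<0$, and $*=\beta$ otherwise. Almost every marked surface has a bi-infinite sequence of presentations related by Rauzy–Veech moves, along which $\sum h_a$ increases from $0$ to $\infty$. The move leading to a given presentation increases this sum by $h_*$. We always use the presentation with
$$\textstyle\sum h_a-h_*<d\le\sum h_a .$$
It has $\sum h_a\le 2d$. Call $(\pi,\eta)$ the *past*. Since the choice of presentation involves only the past,
$$\text{given the past, the } l_a \text{ are independent exponentials with means } w_a=1/h_a.\tag{2.2}$$

Define a directed graph $G$ on $\mathcal A$. It has an edge from each letter to its successor in each order, and one *extra edge* between $\alpha$ and $\beta$, pointing to $*$. The absolute values of the partial sums of $\eta$ form a positive circulation $(y_e)$ on $G$, with $|\sum\eta_a|$ on the extra edge. This identifies the integer lattices of $\eta$ and $y$.

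The total flow $H_a$ through $a$ equals $h_a$, except that $H_*=h_*+|\sum\eta_a|$. For an edge $e=(a\to b)$ put
$$p_e=y_e/H_a,\qquad \check p_e=y_e/H_b .$$
Every vertex other than $*$ has two outgoing edges. So $p$ ranges over a cube $(0,1)^{d-1}$, and it determines $y$ up to scale.

Let $P$ be the stochastic matrix defined by $p$. Let $D_a$ be the principal minor of $1-P$ omitting $a$, and let $D=D(P)=\sum D_a$. Then $D$ is the product of the nonzero eigenvalues of $1-P$, and $H_a/\sum H_b=D_a/D$.

**Lemma 1.** *For each irreducible $\pi$ occurring in this stratum and each sign of $\sum\eta_a$, the image of $\mu$ in the coordinate $p$ dominates $dp/(\mathcal ZD)$. If $1$ and $1'$ are the first top and bottom letters, then*
$$dp=\frac{H_*^2}{H_1H_{1'}}\,d\check p.\tag{2.3}$$

*Proof.* Substitute $y_e=H_ap_e$, and integrate out the conservation laws at the vertices $a\neq *$. This gives
$$d\eta=D_*^{-1}\prod_aH_a^{\mathrm{out}(a)-1}\,dH_*\,dp,$$
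where $\mathrm{out}(a)$ is the out-degree. The reversed chain has the same minors, and the same computation with in-degrees gives (2.3).

Integrating $e^{-\mathrm{area}}$ over $l$ gives $\prod h_a^{-1}$. Integrating over the scale $H_*$ then gives the density
$$\frac{H_*}{h_*D_*}\log\frac{\sum h_a}{\sum h_a-h_*}\ \ge\ \frac{H_*}{D_*\sum H_a}=\frac1D .\qquad\square$$

## 3. A random permutation model

Add a letter $\circ$, and put $\Omega=\mathcal A\cup\{\circ\}$ and $n=d+1$. Close the two orders up through $\circ$ to obtain $n$-cycles $\sigma$ (top) and $\tau$ (bottom), and put $\rho=\sigma^{-1}\tau$. The cycles of $\rho$ are the vertex classes of the polygon with sides $l_a+i\eta_a$. The cone angle of a class is $2\pi$ times the number of its elements other than $\circ$ and $\alpha$.

Let $\mathcal S$ be the set of $\pi$ for which $\circ$ lies in a 2-cycle of $\rho$ that does not contain $\alpha$, and the other cycles have lengths $m_i+1$ once $\alpha$ is deleted. The irreducible elements of $\mathcal S$ present surfaces of our stratum.

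Define the *model* $\nu$ by choosing $\pi\in\mathcal S$, the sign, and $p$ independently and uniformly. After conditioning on the length of the cycle of $\alpha$, we may fix $\rho$, $\circ$ and $\alpha$. Then $\rho$ is even and has no fixed points, and $\sigma$ is uniform subject to two conditions: $\sigma\alpha=\circ$, and both $\sigma$ and $\sigma\rho$ are $n$-cycles.

**Lemma 2.** *Prescribe $m\le n/\log n$ values of $\sigma$ injectively, including $\sigma\alpha=\circ$, without closing a cycle of $\sigma$ or of $\sigma\rho$. Then the number of admissible completions is $(2+O(m/n))(n-m-1)!/n$.*

*Proof.* Let $\sigma'$ and $\tau'$ be the first return maps of $\sigma$ and $\sigma\rho$ to the set of unused values. Then $\tau'=\sigma'\rho'$, where $\rho'$ depends only on the prescribed values, is even, and has at most $2m$ fixed points. Completions correspond bijectively to choices of $\sigma'$, and are admissible exactly when $\sigma'$ and $\tau'$ are cyclic. Apply (B). $\square$

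Taking $m=1$ gives
$$|\mathcal S|=(2+o(1))\,d\,n_\kappa.\tag{3.1}$$

Let $\hat G$ be the graph on $\Omega$ with edges $x\to\sigma x$ and $x\to\tau x$. Following an edge out of $x$ reveals $\sigma(x)$ or $\sigma(\rho x)$. By Lemma 2, a newly revealed value equals any given point with probability $O(1/n)$. Call it a *collision* if it lies within two $\rho$-steps of a point already seen. An exploration can return to known territory only through a collision. In particular, the expected number of directed cycles of any fixed length is bounded.

A *top run* or *bottom run* is a set of letters consecutive in that order. Write $|a|_t=\min(\pi_t(a),d+1-\pi_t(a))$, and define $|a|_b$ in the same way.

**Lemma 3.** *There is $c_0>0$ such that the following hold whp under $\nu$.*

(a) *At least $c_0\min(|S|,|S^c|)$ edges leave any vertex set $S$, both in $\hat G$ and in $G$.*

(b) *If $J$ is a top run and $J'$ is a bottom run with $|J'|\ge d^{0.6}$, then $|J\cap J'|\preceq1+|J||J'|/d$.*

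(c) *$|a|_t\,|a|_b\ge d/\log^3d$ for all $a$, and $\pi$ is irreducible.*

(d) *If $J_1,J_2$ are disjoint top runs of $\lfloor d^{1-2\gamma}\rfloor$ letters, then $|J_1\cap\tau^{-1}J_2|\ge\frac12d^{1-4\gamma}$.*

*Proof.* The law of $\sigma$ is at most $Cn^3$ times each of the following laws: $\sigma$ a uniform permutation, $\sigma$ a uniform $n$-cycle, and $\tau$ a uniform $n$-cycle.

(a) Suppose $|S|=m\le n/2$ and at most $r=cm$ edges of $\hat G$ leave $S$. Then $|\rho S\setminus S|\le r$, so $S$ consists of at most $r$ arcs and some full cycles of $\rho$. There are at most $\binom n{\le r}^2\binom{n/2}{\le m/2}$ such sets. A uniform permutation satisfies $|\sigma S\setminus S|\le r$ with probability at most $\binom n{\le r}^2/\binom nm$.

For small $c$, the total probability is therefore at most $n^C(m/n)^{m/4}$. This sums to $o(1)$ over $m\ge m_0$, for a large constant $m_0$. Smaller sets are handled by connectivity.

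(b) It suffices to treat $|J|\le d^{0.4}$. If $\sigma$ is a uniform cycle, then $J$ is a uniform subset. So with overwhelming probability at most $\log d$ points $x\in J$ have $\rho^{-1}x\in J$.

Now let $\tau$ be a uniform cycle, and explore $J$ using $\sigma=\tau\rho^{-1}$. At every step other than those just counted, the bottom position of $\rho^{-1}x$ is still unrevealed. The step then lands in $J'$ with conditional probability at most $2|J'|/n$. Apply Chernoff's bound.

(c) Let $m\le m'$ be dyadic with $mm'\le4d/\log^3d$. Reveal the first and last $m$ letters of one order, and then the first and last $m'$ letters of the other. The two sets meet only if there is a collision with the first set, which has probability $O(mm'/d)$. Sum over $m$ and $m'$.

If $\pi$ were reducible, then by (a) for $\hat G$ an invariant initial run or its complement would have bounded size. This contradicts the bound just proved. So $\pi$ is irreducible and $G$ is strongly connected. Now (a) for $G$ follows, because $G$ and $\hat G$ differ in five edges.

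(d) If $\sigma$ is a uniform cycle, we are counting the $a\in J_1$ with $\rho a\in\sigma^{-1}J_2$. The mean is $(1+o(1))d^{1-4\gamma}$, and a transposition of the top order changes the count by $O(1)$. Apply the bounded differences inequality for permutations. $\square$

## 4. The model describes the Masur–Veech measure

**Proposition 4.** *An event that depends on $\pi$, the sign and $p$, and that holds whp under $\nu$, also holds whp under $\mu$.*

*Proof.* Let $\mathcal G$ be such an event, intersected with that of Lemma 3. By Lemma 1, (2.1) and (3.1), it suffices to prove
$$\liminf E_\nu[1_{\mathcal G}/D]\ge\tfrac12.\tag{4.1}$$
By symmetry we may assume $*=\alpha$.

*Short cycles.* Call a directed cycle $(x_i)$ of $\hat G$ *generic* if the sets $\{\rho^{-1}x_i,x_i,\rho x_i\}$ are disjoint and avoid $\circ$, $\alpha$ and $\beta$. Let $\mathsf n_j$ be the number of generic cycles of length $j\le L=\lfloor\log^2n\rfloor$. Every nonconstant word in $\sigma,\tau$ can occur, so Lemma 2 gives
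$$E\,\mathsf n_j=\frac{2^j-2}{j}\bigl(1+O(j^2/n)\bigr),\qquad \operatorname{Var}\mathsf n_j\le E\,\mathsf n_j+O(4^jj^C/n).$$
For the variance, note that if two distinct cycles share values of $\sigma$, each unshared stretch of the second has one more prescribed value than it has free vertices. The same count for factorial moments shows that the $\mathsf n_j$ with $j$ bounded converge to independent Poisson variables.

Fix $j_0$, and call generic cycles of length at most $j_0$ *short*.

*The determinant for the simple random walk.* Let $P_0$ be the simple random walk on $\hat G$, and let $P_1=(1+P_0)/2$. By Lemma 3(a), $P_1$ has norm at most $1-c$ on vectors of mean zero. Expand $\log(1-P_1)$ and truncate after $L$ terms. This gives
$$-\log D(P_0)=\sum_{j=1}^{L}c_j\,(\operatorname{tr}P_0^j-1)+o(1),\qquad c_j=\sum_{m=j}^L\binom mj\frac{2^{-m}}m\le\frac1j,$$
and $c_j\to1/j$ for fixed $j$.

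Bound the traces below by the contributions of generic cycles and of repetitions of short cycles. By the moment estimates,
$$E\,\Bigl|\sum_{j_0<j\le L}c_j\,(j2^{-j}\mathsf n_j-1)\Bigr|\le C2^{-j_0/2}+o(1).$$
So there is $\epsilon_0$, tending to $0$ as $j_0\to\infty$, such that with probability at least $1-\epsilon_0-o(1)$,
$$\frac1{D(P_0)}\ge(1-\epsilon_0)\,e^{-\sum_{j\le j_0}1/j}\prod_{C\text{ short}}\frac1{1-2^{-|C|}}.\tag{4.2}$$

*Restoring the weights.* Let $\mathcal B$ be generated by $\pi$ and the values of $p$ on short cycles. Let $p_C$ be the product of $p_e$ along $C$. Since $D$ is affine in each row, $E[D\mid\mathcal B]=D(\bar P)$, where $\bar P$ replaces the remaining coordinates of $p$ by $1/2$.

View $\bar P$ as a chain on $\Omega$ that never enters $\circ$. This does not change $D$. The nonzero rows of $\Delta=\bar P-P_0$ lie in the set $W$ consisting of $\alpha$, $\beta$ and the short cycles. For any stochastic matrix we have $D(P)=\det(1-P+\Pi)$, where $\Pi$ is the averaging projection. Since $\Delta\Pi=0$,
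$$\frac{D(\bar P)}{D(P_0)}=\det\Bigl(1-\tfrac12\Delta\sum_{m\le L}P_1^m\Bigr)+o(1).$$

A walk that leaves $W$ can return within $L$ steps only through a collision. Condition on one or two short cycles and apply Lemma 2: the expected probability of such a return is $O(L^2/n)$. So whp only paths inside $W$ contribute, and the ratio equals
$$\frac{\det(1-\bar P|_W)}{\det(1-P_0|_W)}+o(1)=\prod_{C\text{ short}}\frac{1-p_C}{1-2^{-|C|}}+o(1).$$
Together with (4.2), this gives, with probability at least $1-\epsilon_0-o(1)$,
$$\frac1{D(\bar P)}\ge(1-2\epsilon_0)\,Y,\qquad Y=e^{-\sum_{j\le j_0}1/j}\prod_{C\text{ short}}\frac1{1-p_C}.$$

*The constant.* For a cycle of length $j\ge2$ we have $E(1-p_C)^{-1}=\zeta(j)$. So in the Poisson limit,
$$\log EY=-1+\sum_{j=2}^{j_0}\frac{(2^j-2)(\zeta(j)-1)-1}{j}.$$
Write $\zeta(j)-1=\sum_{i\ge2}i^{-j}$ and let $j_0\to\infty$. The right side tends to
$$-2\log2+\sum_{i\ge3}\log\frac{(i-1)^2}{i(i-2)}=-\log2 .$$
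Also $E(1-p_C)^{-3/2}=1+\frac32 2^{-j}+O(3^{-j})$, so the limiting variables $Y$ have $3/2$-moments bounded uniformly in $j_0$.

Finally, Cauchy–Schwarz gives $E[1_{\mathcal G}/D\mid\mathcal B]\ge\nu(\mathcal G\mid\mathcal B)^2/D(\bar P)$. Letting $d\to\infty$ and then $j_0\to\infty$ proves (4.1). $\square$

## 5. Typical heights

Let $A_a$ and $B_a$ be the expected left endpoints of $I_a$ and $TI_a$, given the past. They are the sums of $w$ over the letters preceding $a$ in the top and bottom orders. Define the sets of unusually wide letters
$$\mathcal E_c=\{a:\ w_a\ge d^{-c}|a|_t^{1/2}\}.$$
Let $\mathcal J$ be the family of sets $J_1\cap J'$ and $J_1\cap\tau^{\pm1}J_2$, where $J_1,J_2$ are top runs and $J'$ is a bottom run.

**Proposition 5.** *Whp under $\mu$, the past satisfies Lemma 3 and the following, and also the same statements with top and bottom exchanged.*

(P1) *$h_a\preceq1$ and $y_e\ge d^{-1.2}$ for all $a$ and $e$.*

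(P2) *$\sum_{a\in S,\ w_a\le u}w_a\preceq|S|+u$ for all $S\in\mathcal J$ and $u>0$.*

(P3) *The first $m$ letters, and the last $m$ letters, of either order satisfy $\sum w_a^2\preceq m$.*

(P4) *For $c\in\{\gamma/7,4\gamma,11\gamma\}$ we have $|\mathcal E_c|\preceq d^{2c}$, and $|B_a-A_b|\ge d^{1-6c}$ for all $a,b\in\mathcal E_c$.*

Call such a past *good*. Note that the first and last top letters belong to $\mathcal E_c$.

*Proof.* By Proposition 4 we may work under $\nu$, which is symmetric between top and bottom. Fix a small $\epsilon>0$. In this proof, $\preceq$ allows factors $d^{O(\epsilon)}$, and at the end we let $\epsilon\to0$ slowly.

Normalize $y$ so that $\xi=\log H$ has mean zero. Step 1 shows that this differs from the normalization of Section 2 by a factor $d^{O(\epsilon)}$.

*Step 1: local bounds on heights.* For $e=(a\to b)$ we have $\xi_b-\xi_a=\log p_e-\log\check p_e$. By the spectral gap of $G$, for any set $S$ of $m$ vertices,
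$$\frac1m\sum_{a\in S}\xi_a=\sum_e\vartheta_e(\log p_e-\log\check p_e),\qquad\|\vartheta\|_2\le Cm^{-1/2},$$
where $\vartheta$ depends only on $G$ and $S$.

The directed diameter of $G$ is $O(\log d)$. So the Jacobian in (2.3) is at most $d^{C}$, except with probability $d^{-10}$. Under $dp$, the variables $\log p_e+1$ are independent at different vertices, have exponential tails, and are centred apart from $O(1)$ edges. The same holds for $\check p$ under $d\check p$. Hence
$$\Pr\Bigl(\Bigl|\frac1m\sum_{a\in S}\xi_a\Bigr|\ge\epsilon\log d\Bigr)\le d^{C-c\epsilon\sqrt m}+d^{-10}.$$
Fix a large $m=m(\epsilon)$. Except with probability $d^{-5}$, every ball of radius $2m$ contains fewer than $m$ vertices with $H\ge d^\epsilon$, and fewer than $m$ with $H\le d^{-\epsilon}$.

Consider the vertices within distance $3m$ of a first or last letter, or of a directed cycle of length at most $m$. Their number is bounded in probability. Condition on the event that $p_e\ge1/\log d$ at all of them. This event holds whp, and the coordinates of $p$ stay independent.

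Suppose $H_a\ge d^{2\epsilon}$, and follow the heavier outgoing edge $m$ times. Either we visit $m$ distinct vertices with $H\ge d^\epsilon$, or we reach a cycle of length at most $m$. In the second case every vertex within $m$ forward steps of the cycle has $H\ge d^\epsilon$. Both are impossible, so $H\le d^{2\epsilon}$.

Going backwards from $a$ along either order, we meet a vertex with $H\ge d^{-\epsilon}$ within $m$ steps. Therefore
$$w_a\preceq z_a:=\prod_{e\in F_a}p_e^{-1/2},$$
where $F_a$ consists of the $m$ top edges and $m$ bottom edges preceding $a$. For $a$ within distance $m$ of a first or last letter, the conditioning gives $w_a\preceq 1$, and we take $F_a=\emptyset$.

For any bounded set $F$ of distinct edges, $E\prod_{e\in F}p_e^{\epsilon-1}=O(1)$. Each $z_a$ shares variables with only boundedly many others. So Bernstein's inequality gives (P2) with overwhelming probability, and Markov's inequality gives (P3). Markov's inequality also gives
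$$\sum_aw_a^2+\sum_e1/y_e\le d^{1.1},\tag{5.1}$$
and (P1) follows.

Call $p$ *regular* if $H\le d^{2\epsilon}$, $w\preceq z$, and (P2) and (5.1) hold. Regularity fails with probability at most $d^{-0.09}$.

*Step 2: stability.* Let $p$ and $p'$ be regular and differ at $O(1)$ vertices. Put $u=\xi'-\xi$. Summing over tails of edges gives
$$\sum_e\sqrt{y_ey'_e}=\sum_a\sqrt{H_aH'_a}-O(d^{2\epsilon}).$$
Summing over heads gives
$$\sum_{e=(a\to b)}\tfrac12\bigl(y_ee^{u_b/2}+y'_ee^{-u_b/2}\bigr)=\sum_b\sqrt{H_bH'_b}.$$
Subtracting, we obtain
$$\sum_{e=(a\to b)\text{ unchanged}}\sqrt{y_ey'_e}\,\Bigl(\cosh\frac{u_b-u_a}2-1\Bigr)\preceq1.$$
By (5.1) and Cauchy–Schwarz, $\sum_e|u_b-u_a|\preceq d^{0.55}$. Lemma 3(a) then gives $\sum_a|u_a|\preceq d^{0.55}$. Using (5.1) once more,
$$\sum_a|w_a-w'_a|\le d^{0.9}.\tag{5.2}$$

*Step 3: proof of (P4).* If $a\in\mathcal E_c$, then $z_a\ge d^{-c-C\epsilon}|a|_t^{1/2}$. Call a letter satisfying this inequality *marked*. The probability that $a$ is marked is $\preceq d^{2c}/|a|_t$, which bounds $|\mathcal E_c|$. If $F_a\cap F_b=\emptyset$, the product of the two bounds controls the probability that both are marked.

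Put $r=d^{1-5c}\ge d^{0.95}$, and call $(a,b)$ *close* if $|B_a-A_b|\le3r$. For regular $p$, a run of $j\ge r$ letters has $j\preceq\sum w\preceq j$. So the letters $b$ close to a given $a$ form a top run of $\preceq r$ letters, and
$$\sum_{b\text{ close to }a}\frac1{|b|_t}\preceq\frac r{\max(r,|a|_b)}.$$
By Lemma 3(b,c), the number of letters with $|a|_t\le j$ and $|a|_b\le j'$ is $\preceq jj'/d$ whenever $j'\ge r$. Summing dyadically gives the first of the bounds
$$\sum_{(a,b)\text{ close}}\frac1{|a|_t|b|_t}\preceq\frac rd,\qquad\sum_{(a,a)\text{ close}}\frac1{|a|_t}\preceq\frac rd.\tag{5.3}$$
For the second, cut the top order into runs of $r$ letters. The letters $a$ of one run with $(a,a)$ close lie in a bottom run of $\preceq r$ letters, and Lemma 3(b,c) applies again.

Now fix $a,b$ with $a=b$ or $F_a\cap F_b=\emptyset$. Resample the variables entering $z_a$ and $z_b$, and call the result $p'$. It has the same law as $p$ and is independent of whether $a$ and $b$ are marked. By (5.2), if $p$ is regular and $|B_a-A_b|\le2r$, then either $p'$ is irregular or $(a,b)$ is close for $p'$.

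By (5.3), the expected number of such marked pairs is $\preceq d^{4c}(d^{-0.09}+r/d)=o(1)$.

If $F_a$ meets $F_b$, then $a$ and $b$ are within $m$ places in one of the orders. Then $|B_a-A_b|\le r$ forces $|B_a-A_a|\le2r$ or $|B_b-A_b|\le2r$, a case already treated. $\square$

## 6. Itineraries are nearly Markov

Fix a good past. The lengths are random, as in (2.2). Write $a(x)$ for the letter with $x\in I_{a(x)}$.

**Independent shears.** Cut the top order into *blocks* of $\lfloor d^{1-\gamma}\rfloor$ letters, with a uniformly random offset. Call the letters left over at the two ends *outer*. The first and last $\lfloor d^{1-2\gamma}\rfloor$ letters of a block form its *margins*, and the rest form its *core*.

By Lemma 3(d), (P2) and (P3), we can choose $\lfloor d^{1-4\gamma}/4\rfloor$ pairs $(a,\tau a)$ in each block, with $a$ in the left margin, $\tau a$ in the right margin, and $w_a+w_{\tau a}\preceq1$.

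Let $\mathcal F$ be generated by the offset, the lengths of the unpaired letters, and the sum $l_a+l_{\tau a}$ for each pair. Given $\mathcal F$, the ways in which these sums are split are independent and log-concave. The two letters of a pair are adjacent in the bottom order and lie in the same block. So, given $\mathcal F$:

- each block occupies a fixed subinterval of $I$;
- the restrictions of $x\mapsto(a(x),Tx)$ to different blocks are independent;
- on the core of a block this map is $F(x-\mathsf s)$, where $F$ is fixed and the *shear* $\mathsf s$ is the centred total length of the paired letters in the left margin.

Let $\Lambda$ be the event that:

- $l_a\le w_a\log^2d$ for all $a$;
- each initial or final run of $m$ letters has total length within $d^{o(1)}\sqrt m$ of its mean;
- $\#\{a\in S:l_a\le tw_a\}\le4t|S|+\log^2d$ for all $t>0$, whenever $S$ is a run or the set of paired letters of a block.

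This event has overwhelming probability. We discard the negligible set of values of $\mathcal F$ for which it does not have overwhelming conditional probability. For the remaining values, each shear is log-concave with standard deviation $d^{o(1)}R$, where $R=d^{1/2-2\gamma}$.

**The Markov chain.** An *obstacle* is a letter that is outer, or lies in a margin, or belongs to $\mathcal E_{4\gamma}$. Cut $I$ into intervals of length $R_0=d^{1/2-3\gamma}$. Let $\mathcal O$ be the union of those within distance $d^{0.6}$ of $A_b$ for some obstacle $b$. Call the other intervals *cells*.

The *states* of the chain are the cells and the single set $\mathcal O$. From state $C$, it emits the letter $a$ and moves to state $C'$ with probability
$$E\bigl[\,|C\cap I_a\cap T^{-1}C'|\ \big|\ \mathcal F\bigr]\big/|C|.$$
Length is a stationary measure.

**Lemma 6.** *From any state, the chain is within $d^{-100}$ of stationarity in total variation after $n_0=d^{o(1)}$ steps.*

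*Proof.* We show that on $\Lambda$, for all unions of states $S$ and $S'$,
$$|S\,\triangle\,T^{-1}S'|\succeq\min(|S|,|I\setminus S|).$$
Cheeger's inequality for the bipartite graph of transitions then bounds the second singular value by $1-d^{-o(1)}$.

We may assume $|S|\le|I|/2$ and $|S'|\le2|S|$. Let $\mathsf S=\{a:I_a\subset S\}$ and $\mathsf S'=\{a:TI_a\subset S'\}$. These are unions of $O(|S|/R_0)$ top runs and bottom runs, respectively.

By (P2) and (P3), each cell and each component of $\mathcal O$ contains a number of intervals $I_a$ that is $\succeq$ its length. So $\mathsf S$ and its complement both have $\succeq|S|$ letters. Lemma 3(a) now gives $|\mathsf S\triangle\mathsf S'|\ge d^{-\epsilon}|S|$ for each small fixed $\epsilon$.

All but $O(|S|/R_0)$ of these letters have $I_a\subset S\triangle T^{-1}S'$. On $\Lambda$, the number of them with $l_a\le d^{-2\epsilon}w_a$ is $\preceq d^{-2\epsilon}|S|$. The others have total length $\succeq d^{-3\epsilon}|S|$. $\square$

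Let $\mathbf m$ be the joint law of the lengths and the offset, times $dx/d$ on $I$. Put $a_j=a(T^jx)$. Define a second sequence by $\tilde a_0=a_0$, $\tilde a_1=a_1$, and letting $\tilde a_2,\tilde a_3,\dots$ be emitted by the chain started from the state containing $T^2x$. By stationarity, $\tilde a_j$ has the same distribution as $a_j$.

**Lemma 7.** *For $K\le d^{\gamma/4}$, the two sequences can be coupled so that, for every letter $a$,*
$$\mathbf m\bigl(a_0=a,\ a_j\ne\tilde a_j\text{ for some }j\le K\bigr)\preceq d^{-\gamma/7}\,w_a/d .$$

*Proof.* *Steps from a cell.* Condition on $\mathcal F$, and let $x$ lie in a cell. With overwhelming probability $x$ lies in the core of a block. Translating the shear by at most $R_0$ changes its law by $\preceq R_0/R=d^{-\gamma}$ in total variation. So the law of $(a(x),Tx)$ is that close to its average over the cell.

With overwhelming probability $a(x)$ lies in a fixed top run of $\preceq R$ letters, none of them in $\mathcal E_{4\gamma}$. Each letter $b$ of this run has probability $\preceq w_b/R$. By Lemma 3(b) and (P2), for any interval $Y$ with $|Y|\ge d^{0.6}$,
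$$\Pr\bigl(Tx\in Y,\ a(x)\notin\mathcal E_c\bigr)\preceq|Y|/d+d^{2\gamma-c},\qquad c\in\{4\gamma,11\gamma\}.$$

Use $c=4\gamma$ for blocks, and for the parts of $\mathcal O$ near margins and outer letters. The rest of $\mathcal O$ consists of $\preceq d^{8\gamma}$ intervals of length $O(d^{0.6})$ around the letters of $\mathcal E_{4\gamma}$. By (P4), no letter of $\mathcal E_{11\gamma}$ is mapped there, so for these intervals we may use $c=11\gamma$.

It follows that $Tx$ lies in $\mathcal O$, or in one of $K$ given blocks, with probability $\preceq Kd^{-\gamma}$.

*The first step.* Call the start *good* if $a_0$ is unpaired and $T^2x$ lies in a cell outside the block containing $Tx$. We claim that
$$\mathbf m(a_0=a,\ \text{the start is not good})\preceq d^{-\gamma/7}w_a/d.\tag{6.1}$$
Averaging over the offset disposes of the cases where $a_0$ lies in a margin or $T^2x$ lies near one.

For the other cases put $m=|a|_b$. On $\Lambda$, measure positions from the nearer end of $I$. This shows that $a_1$ lies in a top run $J$, determined by the past, of $\preceq\sqrt m$ letters, all satisfying $|b|_t=d^{o(1)}m$.

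Let $b\in J\setminus\mathcal E_c$. The difference between the left endpoints of $TI_a$ and $I_b$ is a signed sum of lengths, taken over the symmetric difference of an initial bottom run and an initial top run. By Lemma 3(a) it has $\succeq m$ terms. Given $l_a$ and $l_b$, it therefore has density $\preceq m^{-1/2}$, and
$$E\,|TI_a\cap I_b|\preceq w_aw_b/\sqrt m .$$
By Lemma 3(b) and (P2), for any bottom run $J'$ with $|J'|\ge d^{0.6}$,
$$\mathbf m(a_0=a,\ a_1\in J'\setminus\mathcal E_c)\preceq(|J'|/d+d^{-c})\,w_a/d.\tag{6.2}$$

Suppose $T^2x$ lies near an outer letter or in the block of $Tx$. Then $a_1$ lies in one of three bottom runs of $\preceq d^{1-\gamma}$ letters, and $a_1\notin\mathcal E_{\gamma/7}$ by (P4).

Suppose $T^2x$ lies near a letter of $\mathcal E_{4\gamma}$. Then $a_1$ lies in one of $\preceq d^{8\gamma}$ bottom runs of $\preceq d^{0.6}$ letters, and $a_1\notin\mathcal E_{11\gamma}$ by (P4).

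In both cases (6.2) gives (6.1).

*The coupling.* Given $\mathcal F$, the point $Tx$ is uniform and independent of the splits. It determines whether $a_0$ is paired, and determines $a_0$ if it is not. Reveal the splits in the block containing $Tx$. This determines $a_1$ and $T^2x$.

After a good start, continue one step at a time. As long as the orbit lies in a cell of a block not yet visited, its next step can be coupled with the chain. Each of the $K$ steps fails with probability $\preceq Kd^{-\gamma}$. After a start that is not good, run the chain independently. $\square$

## 7. A doubling law

Let $V_t$ be the vertical flow, and let $\|\cdot\|$ be the $L^2$ norm for normalized area. Let $\mathsf u_t$ be the uniform probability measure on $[0,t]$. For $t\in2^{\mathbb Z}$, the infinite convolution $\chi_t=\mathsf u_{t/2}*\mathsf u_{t/4}*\cdots$ is a smooth density supported on $[0,t]$. For $v\in E^u$ put
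$$\phi_t(x)=-\int\chi_t'(s)\,\Phi_v(x,s)\,ds,\qquad M(t)=t^2\|\phi_t\|^2 .$$
Then $\phi_{2t}=\frac1t\int_0^t\phi_t\circ V_s\,ds$, and in particular $M(2t)\le4M(t)$.

Let $\varepsilon$ and $L$ be the powers of two nearest to $d^{-2}$ and $d^\theta$. Put $\mathcal N=\max_{\varepsilon\le t\le L}M(t)$. Write $|v|$ for the Hodge norm.

**Proposition 8.** *Let $2\le k\le d^\theta$, and let $v$ span the $k$-th Oseledets line. Whp under $\mu$,*
$$|M(2t)-2M(t)|\le d^{-\theta/2}\mathcal N\qquad(d^{2\theta}\le t\le d^{3\theta}),\tag{7.1}$$
$$|v|^2\le d^C\mathcal N,\qquad M(t)\le d^C(\mathcal N+t^2|v|^2)\quad(t\ge1),\tag{7.2}$$
*where $C$ is an absolute constant.*

*Proof.* *Step 1: a norm determined by the past.* Let $f_a$ be the period of $v$ on the return loop through the rectangle of $a$. The backward Rauzy–Veech path depends only on the past. So, in the coordinates $f$, does the sum $E_k$ of the first $k$ Oseledets lines.

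Backward induction cuts each rectangle at a dense set of heights, and the values of $\Phi_v$ on the pieces are the pulled-back periods. So the restriction of $\Phi_v$ to a rectangle is determined by the past and $f$.

By (P1), the strip of height $\varepsilon$ above $I$ contains no zero. Hence $\phi=\phi_\varepsilon$ is a function $\phi(a,t)$ of the rectangle $a$ and the height $t$, determined by the past and $f$. Put $W_a(t)=\int_0^t\phi(a,\cdot)$, so that $W_a(h_a)=f_a$. Define
$$q_a^2=f_a^2+\int_0^{h_a}\bigl(W_a^2+\varepsilon^2\phi(a,\cdot)^2\bigr),\qquad Q(v)=\frac1d\sum_aw_aq_a^2 .$$
Then $Q$ is a positive definite quadratic form on $E_k$ that depends only on the past. We claim that the Oseledets vector satisfies, whp,
$$\frac1d\sum_al_aq_a^2\preceq\mathcal N,\qquad Q(v)\preceq k\mathcal N.\tag{7.3}$$

The function $\phi_t-\phi_{2t}$ is the vertical derivative of $-\int_0^t(1-s/t)\,\phi_t\circ V_s\,ds$, whose norm is at most $M(t)^{1/2}$. Summing over scales, $\phi-\phi_1$ is the vertical derivative of a function $U$ with $\|U\|^2\preceq\mathcal N$. Therefore
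$$\frac1d\sum_al_aq_a^2\preceq\mathcal N+\frac1d\int_IU^2 .$$
Whp $I$ lies in the horizontal segment $I^+$ of a fixed length $d^{1+o(1)}$ issuing from the marked point. Since $U$ does not depend on that point, averaging over it proves the first bound.

For the second, consider the part of $Q$ coming from letters with $l_a\le w_a/(k\log d)$. Its trace relative to $Q$ has expectation at most $1/\log d$. So whp it is at most $Q/2$ on all of $E_k$, and the second bound follows from the first.

*Step 2: truncated correlations.* Let $\psi=\mathsf u_{L/2}*\cdots*\mathsf u_\varepsilon$, and let $\tilde\psi$ be its autocorrelation. For $3L\le s\le2d^{3\theta}$ and $v,v'\in E_k$, put
$$\Psi_j=\int_0^{h_{a_0}}\!\!\int_0^{h_{a_j}}\phi(a_0,t)\,\phi'(a_j,t')\,\tilde\psi\bigl(h_{a_0}+\dots+h_{a_{j-1}}+t'-t-s\bigr)\,dt'\,dt .$$
Here $\phi'$, $f'$ and $q'$ refer to $v'$. When $v'=v$,
$$\mathrm{Cor}(s):=\langle\phi_L,\phi_L\circ V_s\rangle=\frac1{\mathrm{area}}\sum_{j\ge0}\int_I\Psi_j\,dx .$$
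Integration by parts gives $|\Psi_j|\preceq q_{a_0}q'_{a_j}$. Also $\Psi_j=0$ for $j\le n_0+2$.

Let $K=\lfloor d^{11\theta}\rfloor$ and $\bar l_a=E[l_a\mid\mathcal F]$. Define the bilinear forms
$$Y_s=\frac1d\sum_{j\le K}\int_I\Psi_j\,dx,\qquad \bar Y=\frac{(\sum\bar l_af_a)(\sum\bar l_af'_a)}{d\sum\bar l_ah_a}.$$
We claim that if $v,v'$ depend only on the past and $Q(v)=Q(v')=1$, then
$$E\,|Y_s-\bar Y|\preceq K^2d^{-\gamma/14}.\tag{7.4}$$

First consider $E[Y_s\mid\mathcal F]$. By Lemma 7 and Cauchy–Schwarz, replacing $a_j$ by $\tilde a_j$ changes it by $\preceq Kd^{-\gamma/14}$ in mean. The stationary mean height is $\succeq1$. So by Lemma 6, with overwhelming probability,
$$K/4\text{ consecutive steps of the chain have total height more than }4d^{3\theta}.\tag{7.5}$$
We may therefore extend the sum to all $j$ at negligible cost.

Suspend the chain with roof function $h$. This gives a Markov semigroup, for which $\phi'$ has stationary mean $\sum\bar l_af'_a/\sum\bar l_ah_a$. By Lemma 6, two trajectories can be coupled up to a time shift $\preceq1$, except with probability $2d^{-100}$. So averaging the semigroup against $\mathsf u_t$, for $t\ge\sqrt L$, contracts oscillation by a factor $\preceq L^{-1/2}$.

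Up to translation, $\tilde\psi$ is a convolution of uniform measures, at least $c\log d$ of which have $t\ge\sqrt L$. Averaging against $\mathsf u_\varepsilon$ alone already bounds $\phi'$ by $d^{10}$. Hence $\phi'$ may be replaced by its stationary mean with negligible error, and the result is $\bar Y$.

Next consider the fluctuation of $Y_s$ given $\mathcal F$. Let $u=d^{\gamma/8}$. By Lemmas 6 and 7, the terms with $q_{a_0}>u$ or $q'_{a_j}>u$ have total expected absolute value $\preceq K(u^{-1}+d^{-\gamma/14})$.

Resampling one block changes $(a_0,\dots,a_K)$ only on a set of length $\preceq Kd^{1-\gamma}$. So it changes the sum of the other terms by $\preceq K^2u^2d^{-\gamma}$. By the Efron–Stein inequality, that sum has conditional standard deviation $\preceq K^2d^{-\gamma/4}$. This proves (7.4).

Apply (7.4) to a $Q$-orthonormal basis of $E_k$, and return to the Oseledets vector $v$. Since $k\ge2$, it is symplectically orthogonal to the tautological plane, so $\sum l_af_a=0$. Only the $O(d^{1-3\gamma})$ paired letters have $\bar l_a\ne l_a$. Hence $|\bar Y(v,v)|\preceq d^{-3\gamma}Q(v)$. With (7.3), we obtain whp
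$$\int_{3L}^{2d^{3\theta}}|Y_s(v,v)|\,ds\preceq d^{3\theta}k^3K^2d^{-\gamma/14}\mathcal N\le d^{-7\theta}\mathcal N.$$

*Step 3: removing the truncation.* Write $\phi_L(x)$ and $\phi_L(V_sx)$ as sums of contributions from the successive rectangles along the orbit. Up to the factor $d/\mathrm{area}$, $Y_s(v,v)$ is obtained from $\mathrm{Cor}(s)$ by keeping the products of contributions at most $K$ steps apart. The two integrands agree outside the set $\mathcal X$ of points whose orbit of length $3d^{3\theta}$ crosses $I$ more than $K$ times.

Any fixed vertical segment of that length crosses $I^+$ on average $\preceq d^{3\theta}$ times. The function $\phi_L$ does not depend on the marked point. So the full integrand contributes $\preceq d^{3\theta}K^{-1}\mathcal N$ on $\mathcal X$, on average over the marked point.

The truncated integrand contributes
$$\preceq\frac1d\sum_{j\le K}\int_{I'}q_{a_0}q_{a_j}\,dx ,$$
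where $I'$ is the set of points whose next $K/3$ returns, or previous $K/3$ returns, take time at most $4d^{3\theta}$. Apply Lemma 7 and (7.5) to both $T$ and $T^{-1}$. The quadratic form $\frac1d\int_{I'}q_{a_0}^2$ then has expected trace $\preceq kd^{-\gamma/7}$ relative to $Q$. So whp this contribution is $\preceq K\sqrt k\,d^{-\gamma/14}Q(v)$.

Altogether, whp
$$\int_{3L}^{2d^{3\theta}}|\mathrm{Cor}(s)|\,ds\preceq d^{-5\theta}\mathcal N.\tag{7.6}$$

*Step 4: proof of (7.1).* We have $M(t)=t^2\int\mathrm{Cor}(s)\,\Theta_t(s)\,ds$, where $\Theta_t$ is the autocorrelation of $\mathsf u_{t/2}*\cdots*\mathsf u_L$. It is supported in $[-t,t]$. Fourier inversion gives
$$t\,\Theta_t(s)=c_1+O\bigl((L^2+s^2)/t^2\bigr)$$
for an absolute constant $c_1$. Therefore
$$|M(2t)-2M(t)|\le C\,\frac Lt\,M(L)+Ct\int_{3L}^{2t}|\mathrm{Cor}(s)|\,ds,$$
and (7.6) gives (7.1).

*Step 5: proof of (7.2).* Whp all $l_a$ and $y_e$ lie between $d^{-3}$ and $d$. The return loop along the midline of a rectangle then has length at most $d^2$. Each of its points is the centre of an embedded flat disc of radius $d^{-4}$. The mean value inequality gives $|f_a|\le d^C|v|$, for every class $v$.

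The class $v$ is Poincaré dual to the cycle with weights $\pm f_a$ on the $d$ sides of the polygon. So $|v\wedge v'|\le4d^2\max|f_a|\max|f'_a|$. By duality, $|v|\le d^C\max|f_a|$.

By (7.3), $\max q_a^2\le d^C\mathcal N$. This gives the first bound in (7.2). For the second, $\phi_t$ is an average of translates of $\frac2t\int_0^{t/2}\phi\circ V_s\,ds$. That integral is a sum of at most $d^2t$ periods $f_a$ and two pieces of size at most $d^3\max q_a$. $\square$

## 8. Proof of the Theorem

Condition $\mu$ on a non-hyperelliptic component $\mathcal C$. By (A), events that hold whp still do so. Let $\mathsf g_t$ be the Teichmüller flow.

**Lemma 9.** *For each $t\ge1$, with probability $1-O(1/d)$, every $v\in E^u$ satisfies $|v|_{\mathsf g_tX}\ge|v|_X/d$.*

*Proof.* The space $E^u$ is Lagrangian and invariant under the unstable horocycle flow $\mathsf h_s$. Take a basis of $E^u$ that is Hodge-orthonormal at $X$, and complete it to a real symplectic basis.

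The corresponding period matrix of $\mathsf g_t\mathsf h_sX$ is holomorphic in $z=s+ie^{-2t}$. Its imaginary part is the inverse of the Gram matrix of the chosen basis of $E^u$. The trace $\Gamma(z)$ of this inverse is therefore a positive harmonic function with $\Gamma(i)=g$. The Poisson representation gives
$$\int_0^1\Gamma(s+ie^{-2t})\,ds\le Cg .$$
Hodge norms at $X$ and $\mathsf h_sX$ are comparable for $0\le s\le1$, and $\mathsf h_s$ preserves the measure. Hence
$$E\sup_{v\in E^u}\frac{|v|^2_X}{|v|^2_{\mathsf g_tX}}\le Cg .$$
Apply Markov's inequality. $\square$

Let $v$ span the $k$-th Oseledets line, where $2\le k\le g^\theta$. Put $\delta=d^{-\theta/2}$ and $m=\lceil3\log_2d\rceil$. For $j\in\mathbb Z$ define
$$M_j=M(2^j),\qquad N_j=\sup_{i\le j}M_i\min(1,2^{\,i-j+m}),$$
$$\mathsf H_j=|v|^2_{\mathsf g_{j\log2}X},\qquad Z_j=\log(N_j/\mathsf H_j).$$
The numbers $N_j$ are finite and positive, and
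$$N_j/2\le N_{j+1}\le\max(N_j,M_{j+1})\le4N_j .$$
The logarithm of the Hodge norm is 1-Lipschitz along the flow. So the stationary sequence $Z_j$ has bounded increments, and these increments have mean zero.

Fix an integer $r$ and put $J=2rm$. Apply Proposition 8 to $\mathsf g_tX$ for boundedly many values of $t$, and apply Lemma 9. For any fixed $C_1$, whp
$$|M_{j+1}-2M_j|\le\delta N_j\qquad(-m\le j\le J+C_1m),\tag{8.1}$$
$$\mathsf H_0\le d^CN_0,\qquad M_{J+i}\le d^C(N_J+4^i\mathsf H_J)\ \ (i\ge0),\qquad\mathsf H_J\ge d^{-2}\mathsf H_0.\tag{8.2}$$

Call $j$ *active* if $M_j\ge2\delta N_j$. In the range of (8.1), an active $j$ has $M_{j+1}\ge\frac32M_j$. Then $j+1$ is active too, and $M_i=N_i$ once $i\ge j+m$. There are two cases.

*Case 1: $J$ is active.* Then $M_{J+i}\ge2\delta(3/2)^iN_J$. Take $i=C_1m$, with $C_1$ a large absolute constant. By (8.2), $N_J\le4^i\mathsf H_J$. Hence $Z_J-Z_0\le C_2\log d$, where $C_2$ does not depend on $r$.

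*Case 2: $J$ is not active.* Then no $j\in[0,J]$ is active. So $N_j$ is nonincreasing on this range, and $N_{j+2m}\le2\delta N_j$ for $0\le j\le J-2m$. By (8.2), $Z_J-Z_0\le(2-r\theta/3)\log d$.

We always have $|Z_J-Z_0|\le Cr\log d$, and $E(Z_J-Z_0)=0$. It follows that
$$\Pr(J\text{ is not active})\le C/r+o(1).$$
By stationarity the left side does not depend on $J$. Since $r$ is arbitrary, it tends to zero.

In particular, $-m$ is active whp. Then $N_0=M_0$ and $N_1=M_1$, and (8.1) gives $N_1/N_0=2+O(\delta)$. Since $\log(N_1/N_0)$ is bounded,
$$2\lambda_k\log2=E\log\frac{\mathsf H_1}{\mathsf H_0}=E\log\frac{N_1}{N_0}\ \longrightarrow\ \log2 .$$
The sequence of components and the indices $k$ were arbitrary, so the Theorem follows. $\blacksquare$
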